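# Error-correcting codes with feedback on arbitrary channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the best rate of communication with noiseless feedback when an adversary may corrupt a given fraction of the letters. The result covers every finite alphabet and every set of permitted substitutions. In particular, the upper bound of Ahlswede, Deppe and Lebedev for non-binary alphabets is sharp, and the known lower bound for the Z-channel is optimal. The codes come from an epistemic game abstraction, similar to the one Bouyer introduced for Nash equilibria with a public signal. It tracks boundedly many suspect messages and summarizes all the others by one number.

## 1 Introduction

Codes with feedback model transmission over a noisy line when the sender can see what was received. The sender holds one of $M$ messages and sends $n$ letters from an alphabet of size $q$, one at a time. An adversary who knows the code and the message may alter at most $\tau n$ of them. The sender learns each received letter before choosing the next one, and the receiver must name the message with certainty. The best asymptotic rate $\frac1n\log M$, as a function of $\tau$, is the *capacity error function*. The same question is known as the Rényi–Ulam game of searching with lies [Pel02].

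For a binary alphabet, this function was determined by Berlekamp [Ber68] and Zigangirov [Zig76]. For $q\ge3$, Ahlswede, Deppe and Lebedev [ADL06] proved the upper bound

$$
U_q(\tau)=\begin{cases}\log q-h(\tau)-\tau\log(q-1)&\text{if }0\le\tau\le 1/q,\\ (1-2\tau)\log(q-1)&\text{if }1/q\le\tau\le1/2,\\ 0&\text{if }\tau\ge1/2,\end{cases}
$$

where $h$ is the binary entropy. Their codes attain it for $\tau\ge1/q$ and at countably many smaller values; see also [Leb16]. Whether the bound is sharp everywhere is stated as an unsolved problem in [DL21].

Less is known when only some substitutions are permitted. The basic example is the Z-channel, where a $1$ may become a $0$ but a $0$ is never altered. For this channel, Deppe, Lebedev, Maringer and Polyanskii [DLMP22] give a lower and an upper bound, which do not meet. To our knowledge, both problems have remained open.

In this work, we settle both by giving one formula for the capacity error function of every set of permitted substitutions (Theorem 13). Our first result is the upper bound. The adversary has to keep many messages plausible while spending few errors, and we treat this as a two-dimensional mean-payoff objective.

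The main construction is a matching family of codes. It uses a game that resembles the *epistemic game abstraction* of Bouyer [Bou18], designed for games in which a public signal does not reveal who deviated from an equilibrium. A state of that abstraction has one component per suspect player, and a component $\bot$ from which new deviations branch off. Eve prescribes a move for each component, and Adam chooses the public signal. Eve need not find the culprit, provided she punishes all suspects at once.

Here the received letter is the public signal. A suspect is a message that explains the received letters unusually well, and punishing it means forcing errors on it. The component $\bot$ stands for all other messages. We show that the number of suspects can be bounded in terms of the gap to capacity, independently of $n$. Eve then faces a mean-payoff objective of bounded dimension, which we solve explicitly.

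**Further related works.** Shannon [Sha56] solved the case $\tau=1$ for all channels. Dumitriu and Spencer [DS05] treated all channels for a fixed number of errors. For a linear number of errors, wraparound channels are solved in [DL21], and bounds for some asymmetric channels appear in [DLM21]. The works [ZP10, SFN20] constrain the noise by a finite automaton rather than by a global budget.

Several of our tools are classical. The game with one error counter for *every* message, and the binary case of Lemma 3, are due to Berlekamp [Ber68]. Exponential weights on messages go back to Horstein [Hor63]. Obtaining lists of constant size from a small loss of rate is standard in list decoding [Eli91]. Testing a candidate with an impossible transition, as in Section 4.1, is familiar from variable-length coding [Bur76]. Simultaneous punishment under a public signal originates with Tomala [Tom98], and we handle vector payoffs by Blackwell's method [Bla56].

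## 2 Definitions

Logarithms are in base $2$, and $2^{-\infty}=0$. For a real vector $S$, we write $S^+$ for its coordinatewise positive part and $\|S\|$ for its Euclidean norm.

### 2.1 Channels and codes with feedback

Let $X$ be an alphabet of size $q\ge2$. A *channel* is a reflexive relation $\Gamma\subseteq X\times X$. We call $y$ a *possible output* of $x$ when $(x,y)\in\Gamma$. The channel is *complete* if $\Gamma=X\times X$. We set

$$
c(x,y)=\begin{cases}0&\text{if }x=y,\\ 1&\text{if }x\ne y\text{ and }(x,y)\in\Gamma,\\ \infty&\text{otherwise.}\end{cases}
$$

**Definition 1.** A *code* of length $n$ with $M$ messages is a family of maps $f_m\colon X^{<n}\to X$, for $1\le m\le M$. The *cost* of message $m$ on a received word $w=y_1\cdots y_t$, with $t\le n$, is

$$
\mathrm{cost}_m(w)=\sum_{i=1}^{t}c\big(f_m(y_1\cdots y_{i-1}),y_i\big).
$$

The code *corrects $e$ errors* if, for every $w\in X^n$, at most one message has cost at most $e$ on $w$. We write $M_\Gamma(n,e)$ for the largest number of messages of such a code.

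### 2.2 The problem and the formula

**Problem (Capacity error function).** Given $\Gamma$ and $\tau\in[0,1]$, determine

$$
C_\Gamma(\tau)=\limsup_{n\to\infty}\tfrac1n\log M_\Gamma(n,\lfloor\tau n\rfloor).
$$

The answer involves two quantities. For $\lambda>0$, a probability distribution $P$ on $X$ and a letter $y$, let

$$
\rho_\lambda(P,y)=\sum_{x\in X}P(x)\,2^{-\lambda c(x,y)},\qquad H(\lambda)=-\log\ \min_P\max_y\rho_\lambda(P,y).
$$

The minimum is the value of a linear program. Since $P(y)\le\rho_\lambda(P,y)\le1$, we have $0\le H(\lambda)\le\log q$. The second quantity is

$$
\theta=\begin{cases}1/3&\text{if $\Gamma$ is complete and }q=2,\\ 1/2&\text{if $\Gamma$ is complete and }q\ge3,\\ 1&\text{if $\Gamma$ is not complete and any two letters have a common possible output},\\ \infty&\text{if some two letters have no common possible output.}\end{cases}
$$

We will prove that $C_\Gamma=F$, where

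$$
r(\lambda)=\min\{H(\lambda),\theta\lambda\},\qquad F(\tau)=\sup_{\lambda>0}\big(r(\lambda)-\lambda\tau\big).
$$

On $[0,\infty)$, the function $F$ is convex with values in $[0,\log q]$. It is therefore continuous at every $\tau>0$. Taking $P$ uniform and $\lambda\to\infty$ gives $F(0)=\log q$.

### 2.3 Vector payoffs

We use Blackwell's argument [Bla56] in the following form.

**Lemma 2.** *Let $g_1,\dots,g_N\in\mathbb R^d$ have norm at most $G$, and let $S_t=g_1+\dots+g_t$, with $S_0=0$. If $\langle S_{t-1}^+,g_t\rangle\le0$ for every $t$, then every coordinate of $S_N$ is at most $G\sqrt N$.*

*Proof.* Coordinatewise, $0\le S_t^+\le(S_{t-1}^++g_t)^+$. Hence

$$
\|S_t^+\|^2\le\|S_{t-1}^++g_t\|^2\le\|S_{t-1}^+\|^2+G^2,
$$

and so $\|S_N^+\|^2\le NG^2$. ∎

### 2.4 A first result: the upper bound

We start with what the adversary can do against three messages.

**Lemma 3.** *Assume $\theta<\infty$. For every code of length $n$ with three messages, there is a word of $X^n$ on which two messages have cost at most $\lceil\theta n\rceil$.*

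*Proof.* We may assume $n\ge1$, and we build the word letter by letter.

If $\theta=1$, always choose a common possible output of the letters sent by the first two messages.

If $\theta=1/2$, copy the letter of the first message for $\lceil n/2\rceil$ rounds, and that of the second message afterwards.

If $\theta=1/3$, let $e=\lceil n/3\rceil$. Choose the majority letter, so that at most one message pays in each round. If two messages still have cost below $e$ after $n$ rounds, we are done. Otherwise, stop at the first time $t$ when two messages have cost at least $e$. One of these two, say $m$, has cost exactly $e$, and the remaining message $m'$ has cost at most $t-2e$. From then on, copy the letter of $m$. The final cost of $m$ is $e$, and that of $m'$ is at most $(t-2e)+(n-t)\le e$. ∎

**Theorem 4.** *For every channel $\Gamma$ and every $\tau\in[0,1]$, we have $C_\Gamma(\tau)\le F(\tau)$.*

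*Proof.* Every message has cost $0$ on some word, so $M_\Gamma(n,0)\le q^n$. This settles $\tau=0$.

Fix $0<\sigma<\tau$ and let $R=F(\sigma)$. Consider a code of length $n$ with $M$ messages that corrects $\lfloor\tau n\rfloor$ errors. We show that $\log M\le nR+o(n)$. The theorem follows by letting $\sigma$ tend to $\tau$.

Let $k=\lfloor\sqrt n\rfloor$, and write $n=Nk+k_0$ with $0\le k_0<k$. We build a word $w$ and a nonempty set $A$ of messages that have the same finite cost on $w$. For each of the first $k_0$ letters, choose the letter sent most often by the messages that still have cost $0$. Let $A$ be the set of messages of cost $0$ after these rounds, so that $|A|\ge Mq^{-k}$.

We then go through $N$ stages. Each stage uses an option of one of the following two kinds, and defines a loss $\ell$ and a charge $j$.

- *Play.* Append $k$ letters to $w$. Replace $A$ by a nonempty subset $A'$ whose members all pay the same amount $j\in\{0,\dots,k\}$ on these letters. Set $\ell=\log(|A|/|A'|)$. We allow this only if $\ell\le k\log q+\log(k+1)$.
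- *Postpone*, allowed only if $\theta<\infty$. Leave $w$ and $A$ unchanged, and reserve $k$ rounds for the end. Set $\ell=0$ and $j=\theta k$.

The payoff of an option is the vector

$$
g=\big(\ell-kR-\log(k+1),\ \ j-k\sigma\big).
$$

Its norm is $O(k)$, with a constant depending only on $q$.

We claim that at each stage, for every $v\in\mathbb R_{\ge0}^2$, some option satisfies $\langle v,g\rangle\le0$. There are finitely many options, so the vectors $v$ with this property form a closed cone. It is thus enough to treat $v=(1,\lambda)$ with $\lambda>0$. Since $R+\lambda\sigma\ge r(\lambda)$, it suffices to find an option with

$$
\ell+\lambda j\le k\,r(\lambda)+\log(k+1).\tag{1}
$$

If $r(\lambda)=\theta\lambda$, postponing satisfies (1).

Otherwise $r(\lambda)=H(\lambda)$. Give each message of $A$ the weight $2^{-\lambda i}$, where $i$ is what it has paid since the start of the stage. In each round, let $P(x)$ be the fraction of the total weight carried by the messages that send $x$. Appending $y$ multiplies the total weight by $\rho_\lambda(P,y)$, and we choose $y$ so that this factor is at least $2^{-H(\lambda)}$.

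After $k$ rounds the total weight is at least $|A|2^{-kH(\lambda)}$. So for some $j\in\{0,\dots,k\}$, the set $A'$ of messages that paid $j$ satisfies

$$
|A'|\,2^{-\lambda j}\ge\frac{|A|\,2^{-kH(\lambda)}}{k+1}.
$$

This is (1). The option is allowed because $H(\lambda)\le\log q$. The claim is proved.

At each stage, apply the claim to the positive part of the sum of the earlier payoffs. Lemma 2 gives

$$
\sum\ell\le nR+N\log(k+1)+O(k\sqrt N)=nR+o(n),\qquad \sum j\le n\sigma+o(n).
$$

Suppose that $|A|\ge3$ after the last stage. If some rounds were reserved, complete $w$ by applying Lemma 3 to the continuations after $w$ of three messages of $A$. Otherwise $w$ already has length $n$. In both cases, two messages have total cost at most $1+\sum j$. For large $n$ this is at most $\lfloor\tau n\rfloor$, a contradiction.

Hence $|A|\le2$, and $\log M\le1+k\log q+\sum\ell\le nR+o(n)$. ∎

## 3 The epistemic game abstraction

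In the terminology of [Bou18], we define a game of perfect information between Eve, who builds a code, and Adam, who chooses the received letters. We then show how her winning strategies yield codes.

In this section and in Sections 4.1 and 4.2, we fix $\Gamma$ and $\lambda>0$. We set

$$
\Lambda=\lambda+\log q,\qquad d(P,y)=\min\{\Lambda,\,-\log\rho_\lambda(P,y)\}.
$$

Thus $0\le d(P,y)\le\Lambda$ and $2^{d(P,y)}\rho_\lambda(P,y)\le1$.

### 3.1 Construction of the game $\mathcal E(L,n)$

The game has two parameters: a bound $L$ on the number of suspects, and a number $n$ of rounds. A state is a map

$$
u\colon\{\bot,1,\dots,K\}\to[0,\infty],\qquad 0\le K\le L.
$$

The indices $1,\dots,K$ are the *suspects*, and the values of $u$ are *scores*. Initially there is no suspect and $u(\bot)=0$. Each round has three steps.

1. Eve prescribes a distribution $P$ on $X$ for $\bot$, and a letter $x_i$ for each suspect $i$.
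2. Adam chooses a letter $y$. The score of $\bot$ increases by $d(P,y)$, and that of suspect $i$ increases by $\lambda c(x_i,y)$.
3. Adam may create new suspects, as long as their total number stays at most $L$. Each new suspect starts with the current score of $\bot$.

Suspects are never removed, and scores never decrease.

**Example 5.** Take the complete ternary channel and $\lambda=2$, so that $r(\lambda)=1$. If $P$ is uniform, then $\bot$ gains $1$ per round whatever Adam does.

Always playing the uniform distribution is nevertheless a mistake. Adam creates a suspect in the first round and copies its letters until time $n/2$. He then creates a second suspect, so the two scores are about $0$ and $n/2$. He copies the second suspect for $3n/8$ rounds and the first for $n/8$ rounds. Both end with a score of at most $3n/4+O(1)$.

Eve should therefore move $P$ away from the letter $a$ of a suspect whose score is low. For instance, let $P$ be uniform on the two other letters. On output $a$, the component $\bot$ gains $2$. On any other output it gains only $\log(8/5)$, but the suspect gains $2$.

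### 3.2 Interpretation as a random code

Fix a deterministic strategy of Eve in $\mathcal E(L,n)$, a number $M$ of messages, and a margin $D>0$. We define a random code by induction on the length of the received word.

With each word $w$ we associate a history of the game in which Eve follows her strategy and Adam's letters spell $w$. The suspects of this history are labelled by distinct messages. The other messages are *anonymous*. The empty word is associated with the initial state.

Let $|w|<n$, and let $(P,x_1,\dots,x_K)$ be Eve's prescription after the history of $w$.

- If $m$ labels suspect $i$, set $f_m(w)=x_i$.
- If $m$ is anonymous, draw $f_m(w)$ from $P$, using fresh independent randomness.

For each letter $y$, the history of $wy$ continues with Adam choosing $y$. An anonymous message $m$ is *exposed* at $wy$ if

$$
\lambda\,\mathrm{cost}_m(wy)\le u(\bot)-D,
$$

where $u(\bot)$ is the updated score. Adam creates one suspect for each exposed message, labelled by that message. If this would give more than $L$ suspects, we say that an *overflow* occurs at $wy$. We then stop the construction on this branch and complete the code there arbitrarily.

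The scores bound the true costs from below.

**Lemma 6.** *Assume no overflow occurs at any prefix of $w$, and let $u$ be the state associated with $w$. Write $u[m]=u(i)$ if $m$ labels suspect $i$, and $u[m]=u(\bot)$ if $m$ is anonymous. Then every message $m$ satisfies*

$$
\lambda\,\mathrm{cost}_m(w)\ge u[m]-D-\Lambda.
$$

*Proof.* An anonymous message satisfies $\lambda\,\mathrm{cost}_m>u(\bot)-D$. Initially this holds because $D>0$, and later it holds because the message was not exposed. In the round where $m$ is exposed, its cost does not decrease and $u(\bot)$ increases by at most $\Lambda$. So the inequality holds when its suspect is created. From then on, both sides receive the same increments. ∎

Overflows are unlikely once $2^D$ is much larger than $M$.

**Lemma 7.** *The probability that an overflow occurs somewhere is at most $q^n(M2^{-D})^{L+1}$.*

*Proof.* Fix a word $y_1\cdots y_n$ and a set $J$ of $L+1$ messages. For $m\in J$, define $Z_m(0)=1$. If no overflow has occurred along this word before round $t$, and $m$ is anonymous at the start of that round, set

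$$
Z_m(t)=Z_m(t-1)\cdot2^{\,d(P,y_t)-\lambda c(f_m(y_1\cdots y_{t-1}),\,y_t)},
$$

where $P$ is Eve's distribution in round $t$. Otherwise set $Z_m(t)=Z_m(t-1)$.

Condition on all draws made along the word before round $t$. This determines whether an overflow has occurred and, if not, both $P$ and the set of anonymous messages. The multipliers of the anonymous messages are then independent, and each has mean $2^{d(P,y_t)}\rho_\lambda(P,y_t)\le1$. By induction on $t$,

$$
\mathbb E\Big[\prod_{m\in J}Z_m(n)\Big]\le1.
$$

When $m$ is exposed, $Z_m=2^{u(\bot)-\lambda\,\mathrm{cost}_m}\ge2^D$, and $Z_m$ stays constant afterwards. By Markov's inequality, all members of $J$ are exposed along the word with probability at most $2^{-D(L+1)}$.

An overflow requires $L+1$ messages to be exposed along one word. A union bound over the $q^n$ words and the at most $M^{L+1}$ sets $J$ concludes the proof. ∎

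### 3.3 The objective of Eve

A strategy of Eve is *winning for the threshold $p$* if every play that follows it ends in a state where

- the score of $\bot$ is at least $p$, and
- all suspects, with at most one exception, have a score of at least $p$.

The exception leaves room for the message that was really sent.

A number $r$ is *enforceable* if, for every $L$ and every $r'<r$, Eve has a winning strategy in $\mathcal E(L,n)$ for the threshold $r'n$ whenever $n$ is large enough.

### 3.4 Correctness of the abstraction

**Theorem 8.** *If $r$ is enforceable, then for every $\tau\in[0,1]$,*

$$
\liminf_{n\to\infty}\tfrac1n\log M_\Gamma(n,\lfloor\tau n\rfloor)\ge r-\lambda\tau.
$$

*Proof.* We may assume $r-\lambda\tau>0$. Let $0<R<r-\lambda\tau$, and choose $\varepsilon>0$ and $r'<r$ with $R+\varepsilon<r'-\lambda\tau$. Set

$$
L=\lceil(\log q)/\varepsilon\rceil,\qquad M=\lfloor2^{nR}\rfloor,\qquad D=n(R+\varepsilon).
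$$

For large $n$, apply the construction of Section 3.2 to a strategy that is winning for the threshold $r'n$. By Lemma 7, an overflow has probability at most $2^{n(\log q-\varepsilon(L+1))}<1$. Fix an outcome of the draws without overflow. This gives a deterministic code.

Each $w\in X^n$ is now associated with a full play of Eve's strategy. By Lemma 6, all messages but at most one satisfy

$$
\lambda\,\mathrm{cost}_m(w)\ge n(r'-R-\varepsilon)-\Lambda.
$$

For large $n$, the right-hand side exceeds $\lambda\tau n$. The code therefore corrects $\lfloor\tau n\rfloor$ errors. ∎

### 3.5 Remarks on the abstraction

In [Bou18], each component is a set of vertices, updated by a subset construction. Our channel has no memory, so a score is enough. In both games, new suspects branch off from $\bot$, and all components are updated in parallel from the same public signal.

The suspects of [Bou18] are players, so their number is given in advance. Here any of the exponentially many messages may become a suspect. Lemma 7 is what restores a bound: giving up $\varepsilon$ in rate leaves at most $\lceil(\log q)/\varepsilon\rceil$ suspects along an entire transmission.

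## 4 Winning strategies for Eve

We now show that $r=r(\lambda)$ is enforceable on every channel. Recall that $0\le r\le H(\lambda)\le\Lambda$ and $r\le\theta\lambda$.

### 4.1 Channels with a forbidden substitution

**Proposition 9.** *If $\Gamma$ is not complete, then $r(\lambda)$ is enforceable.*

*Proof.* There are letters $a,b$ such that

$$
c(b,y)\ge\theta\quad\text{for every possible output $y$ of $a$.}\tag{2}
$$

Indeed, if $\theta=\infty$, take two letters with no common possible output. If $\theta=1$, take $(a,b)\notin\Gamma$, so that every possible output of $a$ differs from $b$.

Call *leader* the suspect of least index among those with a finite score, if there is one. A leader keeps this role until its score becomes infinite. Eve plays as follows.

- If there is no leader, she plays a distribution attaining the minimum in the definition of $H(\lambda)$, with arbitrary letters for the suspects. Then $\bot$ gains at least $H(\lambda)\ge r$.
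- If there is a leader, she prescribes $a$ for it, $b$ for all other suspects, and the point mass on $b$ for $\bot$. If Adam chooses a possible output of $a$, then by (2) every component except the leader gains at least $\min\{\Lambda,\theta\lambda\}\ge r$. Otherwise the leader's score becomes infinite, and we call the round *exceptional*.

New suspects start with the score of $\bot$. By induction, after $t$ rounds of which $j$ are exceptional, every component except the current leader has a score of at least $r(t-j)$. There are at most $L$ exceptional rounds, so the strategy is winning for the threshold $r(n-L)$. ∎

### 4.2 Complete channels

Assume now that $\Gamma$ is complete, and write $z=2^{-\lambda}$. We have $r\le\lambda/2$ and

$$
\rho_\lambda(P,y)=z+(1-z)P(y).
$$

Hence $d(P,y)=-\log\rho_\lambda(P,y)$, and all increments lie in $[0,\lambda]$. The uniform distribution is optimal in the definition of $H$, so

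$$
\bar\rho:=2^{-H(\lambda)}=\frac{1+(q-1)z}{q}.
$$

No suspect can now be eliminated outright. Eve will instead make the sum of any two scores grow at an average rate of at least $2r$. We first consider a single round.

**Lemma 10.** *Consider finitely many nonnegative weights with sum $W$, each at most $(1-\theta)W$. They can be split into at most $q$ groups, each of weight at most $(1-\theta)W$.*

*Proof.* We may assume $W>0$. Sort the weights in non-increasing order.

If $q\ge3$, then $\theta=1/2$. Take the first item at which the cumulative weight is at least $W/2$. The three groups are the items before it, the item itself, and the items after it.

If $q=2$, then $\theta=1/3$. Take the shortest prefix of weight at least $W/3$. If it is a single item, its weight is at most $2W/3$ by assumption. Otherwise all items weigh less than $W/3$, so its weight is less than $2W/3$. The remaining items form the second group. ∎

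**Lemma 11.** *Let $\pi_\bot,\pi_1,\dots,\pi_K\ge0$ and $W=\pi_1+\dots+\pi_K$. Assume $2\pi_i\le W+\pi_\bot$ for $1\le i\le K$. Then Eve has a prescription $(P,x_1,\dots,x_K)$ such that, for every $y\in X$,*

$$
\pi_\bot\big(d(P,y)-r\big)+\sum_{i=1}^K\pi_i\big(\lambda c(x_i,y)-r\big)\ge0.\tag{3}
$$

*Proof.* Suppose first that $\pi_i\le(1-\theta)W$ for every suspect $i$. Split the suspects as in Lemma 10, give each group its own letter, and let $P$ be uniform. Then $d(P,y)=H(\lambda)\ge r$. The suspects with $x_i\ne y$ have total weight at least $\theta W$, so the sum in (3) is at least $(\theta\lambda-r)W\ge0$.

Otherwise, say $\pi_1>(1-\theta)W\ge W/2$. Then $0<2\pi_1-W\le\pi_\bot$, and we can define

$$
s=\frac{\lambda(2\pi_1-W)}{2\pi_\bot}\in(0,\lambda/2].
$$

Give a letter $a$ to suspect $1$, and a different letter to all other suspects. Since $r\le\lambda/2$, the sum in (3) is at least

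$$
\begin{cases}\lambda(W-\pi_1)-\lambda W/2=-\pi_\bot s&\text{if }y=a,\\ \lambda\pi_1-\lambda W/2=\pi_\bot s&\text{if }y\ne a.\end{cases}
$$

It remains to find $P$ with

$$
d(P,a)\ge r+s\qquad\text{and}\qquad d(P,y)\ge r-s\quad\text{for }y\ne a.
$$

If $H(\lambda)\ge r+s$, the uniform distribution works. Otherwise, put $\beta=2^{-r-s}$. Then $\beta<\bar\rho$, and $\beta\ge z$ because $r+s\le\lambda$. Choose $P(a)\in[0,1/q)$ so that $\rho_\lambda(P,a)=\beta$, and spread the remaining mass evenly over the other letters. This gives $d(P,a)=r+s$. As $\sum_y\rho_\lambda(P,y)=q\bar\rho$, every $y\ne a$ satisfies

$$
\rho_\lambda(P,y)=\bar\rho+\frac{\bar\rho-\beta}{q-1}\le2\bar\rho-\beta\le\frac{\bar\rho^{\,2}}{\beta}\le2^{-r+s}.
$$

The last two inequalities use $(\bar\rho-\beta)^2\ge0$ and $\bar\rho\le2^{-r}$. ∎

**Proposition 12.** *If $\Gamma$ is complete, then $r(\lambda)$ is enforceable.*

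*Proof.* For $1\le i\le L+2$, let $u_i(t)$ be the score of suspect $i$ after round $t$ if this suspect exists, and the score of $\bot$ otherwise. Creating a suspect does not change these numbers. The last two indices always carry the score of $\bot$.

Define a vector $S_t$ with one coordinate for each unordered pair of distinct indices:

$$
S_t\{i,j\}=2rt-u_i(t)-u_j(t).
$$

We have $S_0=0$. The increment $g_t=S_t-S_{t-1}$ has coordinates of absolute value at most $2\lambda$, so $\|g_t\|\le2\lambda(L+2)$.

At the start of round $t$, with $K$ suspects present, Eve computes

$$
\pi_i=\sum_{j\ne i}S_{t-1}^+\{i,j\}\quad(1\le i\le L+2),\qquad \pi_\bot=\sum_{i>K}\pi_i.
$$

The term $S_{t-1}^+\{i,j\}$ of $\pi_i$ also occurs in $\pi_j$. Hence $\pi_i\le\sum_{j\ne i}\pi_j$, which is the hypothesis of Lemma 11. Eve plays the prescription given by that lemma. For every answer $y$ of Adam,

$$
\langle S_{t-1}^+,g_t\rangle=\pi_\bot\big(r-d(P,y)\big)+\sum_{i=1}^K\pi_i\big(r-\lambda c(x_i,y)\big)\le0.
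$$

By Lemma 2, all distinct $i,j$ satisfy $u_i(n)+u_j(n)\ge2p$, where

$$
p=rn-\lambda(L+2)\sqrt n.
$$

So at most one index has a score below $p$. Since two indices carry the score of $\bot$, that score is at least $p$. The strategy is thus winning for the threshold $p=rn-o(n)$. ∎

### 4.3 The capacity error function

We can now state the main result.

**Theorem 13.** *For every channel $\Gamma$ and every $\tau\in[0,1]$,*

$$
\lim_{n\to\infty}\tfrac1n\log M_\Gamma(n,\lfloor\tau n\rfloor)=\sup_{\lambda>0}\Big(\min\{H(\lambda),\theta\lambda\}-\lambda\tau\Big).
$$

*Proof.* Theorem 4 bounds the limit superior by $F(\tau)$. By Propositions 9 and 12 and Theorem 8, the limit inferior is at least $r(\lambda)-\lambda\tau$ for every $\lambda>0$. ∎

The two problems from the introduction are special cases.

**Corollary 14.** *For the complete channel with $q\ge3$, we have $C_\Gamma(\tau)=U_q(\tau)$ for every $\tau\in[0,1]$.*

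*Proof.* The case $\tau=0$ is the identity $F(0)=\log q$. With $z=2^{-\lambda}$, the inequality $H(\lambda)\le\lambda/2$ is equivalent to

$$
(1-\sqrt z)\big(1-(q-1)\sqrt z\big)\ge0,
$$

that is, to $\lambda\ge\lambda_0:=2\log(q-1)$. So $r(\lambda)$ equals $\lambda/2$ up to $\lambda_0$, and $H(\lambda)$ afterwards. On $[\lambda_0,\infty)$, the derivative

$$
H'(\lambda)=\frac{(q-1)z}{1+(q-1)z}
$$

decreases from $1/q$ to $0$. There are three cases.

- If $0<\tau\le1/q$, the supremum is attained where $H'(\lambda)=\tau$, that is, at $z=\frac{\tau}{(q-1)(1-\tau)}$. Its value is $\log q-h(\tau)-\tau\log(q-1)$.
- If $1/q\le\tau\le1/2$, it is attained at $\lambda_0$, with value $(1-2\tau)\log(q-1)$.
- If $\tau\ge1/2$, it is $0$. ∎

**Corollary 15.** *Let $X=\{0,\dots,q-1\}$ and $\Gamma=\{(x,y)\mid y\le x\}$, so that errors can only lower a letter. Then*

$$
C_\Gamma(\tau)=\sup_{0<z<1}\log\Big(z^{\tau-1}\big(1-(1-z)^q\big)\Big).
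$$

*In particular, with $0\log0=0$, the capacity error function of the Z-channel is*

$$
(1+\tau)-(1+\tau)\log(1+\tau)+\tau\log\tau.
$$

*Proof.* The channel is not complete and every letter can produce $0$, so $\theta=1$. Let $z=2^{-\lambda}$ and $\gamma=z/(1-(1-z)^q)$. Consider the distributions

$$
P(x)=\gamma(1-z)^{q-1-x},\qquad Q(y)=\gamma(1-z)^y.
$$

The identity $(1-z)^i+z\sum_{j<i}(1-z)^j=1$ gives $\rho_\lambda(P,y)=\gamma$ for every $y$. It also gives $\sum_yQ(y)2^{-\lambda c(x,y)}=\gamma$ for every $x$, so that $\max_y\rho_\lambda(P',y)\ge\gamma$ for every distribution $P'$.

Hence $H(\lambda)=-\log\gamma$, which is at most $\lambda$ because $\gamma\ge z$. Theorem 13 yields the first formula. For $q=2$, it is the supremum of $\log(2-z)+\tau\log z$. This is reached at $z=2\tau/(1+\tau)$, as a limit when $\tau\in\{0,1\}$. ∎

The last expression is the rate achieved in [DLMP22], whose codes are therefore asymptotically optimal.

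## 5 Conclusion

We have determined the capacity error function with feedback for every set of permitted substitutions and every error fraction. The formula contains the theorem of Berlekamp and Zigangirov as the case $\theta=1/3$, and it closes the gaps for non-binary alphabets and for the Z-channel. The codes come from a game with boundedly many suspects, all of which Eve punishes simultaneously.

We leave two questions open. Our codes are obtained by random choice, and we give no efficient encoder or decoder for them. We have also assumed that all permitted substitutions have the same cost, and we do not know whether a formula of the same shape holds for arbitrary costs.
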